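\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[round]{natbib}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newcommand{\N}{\mathcal N}
\newcommand{\E}{\mathbb E}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\eps}{\epsilon}
\newcommand{\Sel}{\textsf{Select}}
\newcommand{\Clo}{\textsf{Close}}
\newcommand{\Pro}{\textsf{Proxy}}
\newcommand{\Pha}{\textsf{Phase}}
\newcommand{\bin}{b_{\mathrm{in}}}
\newcommand{\bout}{b_{\mathrm{out}}}

\title{Optimal Approximation with Logarithmic Adaptivity for\\ Non-Monotone Submodular Maximization under a Knapsack Constraint}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the maximization of a non-negative, non-monotone submodular function under a knapsack constraint when queries are made in parallel rounds. The best ratios known were $1/7-\eps$ in $O(\log n)$ rounds and $1/e-\eps$ in $O(\log^2n)$ rounds. We show that logarithmic adaptivity costs nothing in the ratio. For every fixed $\eps>0$, we obtain the ratio $\kappa-\eps$ in $O(\log n)$ rounds with polynomially many queries. Here $\kappa$ is the best ratio that polynomially many fully adaptive queries can achieve, even under a cardinality constraint. With only $O(n\log^3n)$ queries, still in $O(\log n)$ rounds, we obtain $\chi-\eps$, where $\chi>0.4641$ is the optimal ratio for a matroid constraint and lies within $0.007$ of $\kappa$. Under a cardinality constraint we obtain the optimal ratio $\kappa-\eps$ with both of these bounds.
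\end{abstract}

\section{Introduction}

Many selection tasks, such as summarizing a data set or seeding a social network, ask for a set that maximizes a submodular function within a budget. Objectives that reward diversity are usually non-monotone. We write \textbf{SKP} for this problem and \textbf{SMC} for its unit-cost case. Two resources matter on large inputs: the number of function evaluations (\emph{query complexity}) and the number of sequential rounds in which they are made (\emph{adaptivity}). \citet{BS} showed that a constant ratio requires $\Omega(\log n/\log\log n)$ rounds, even for the monotone SMC.

For the non-monotone SKP, \citet{Cui} obtained the ratio $1/8-\eps$, either with $O(\log n)$ rounds and $\tilde O(n^2)$ queries or with $O(\log^2n)$ rounds and $\tilde O(n)$ queries. \citet{Tran} raised the ratio to $1/7-\eps$ in $O(\log n)$ rounds. The continuous algorithm of \citet{ENV} achieves $1/e-\eps$ in $O(\log^2n)$ rounds. We know of no larger ratio with polylogarithmic adaptivity, even for the SMC.

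Sequential algorithms do much better. Let $\kappa$ and $\chi$ be the best ratios achievable with polynomially many queries under a cardinality constraint and a partition matroid constraint, respectively. Recent work gives $0.4641<\chi\le\kappa<0.4705$, and \citet{CGLSZ} achieve $\chi-\eps$ for the SKP with $n^{O_\eps(1)}$ queries. We ask how much of this survives with $O(\log n)$ rounds, and show that all of it does.

\paragraph{Contributions.} Fix $\eps>0$. All of the following algorithms use $O_\eps(\log n)$ rounds.
\begin{itemize}
\item For the SKP we achieve $\chi-\eps$ with $O_\eps(n\log^3n)$ queries (Theorem~\ref{thm:fast}). Costs are arbitrary and the budget is respected exactly.
\item For the SKP we achieve $\kappa-\eps$ with polynomially many queries (Theorem~\ref{thm:opt}). No algorithm with polynomially many queries beats $\kappa$, whatever its adaptivity. The number of rounds is optimal up to a factor $O_\eps(\log\log n)$.
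\item For the SMC, and for the SKP with small costs, we achieve the optimal ratio $\kappa-\eps$ with $O_\eps(n\log^3n)$ queries (Theorem~\ref{thm:smc}).
\end{itemize}
These are complexity results and not practical algorithms, so we report no experiments. The hidden constants grow like a tower in $1/\eps$. The algorithms also use a finite table of numbers that depends only on $\eps$ and whose existence follows from a minimax argument.

\paragraph{Challenges and Techniques.} The recent sequential algorithms bound the optimum by the value of a candidate plus a linear error term, and remove that term by gradient ascent. The number of ascent steps is polynomial in $n$, and expensive items are handled by enumeration. We avoid both by splitting the optimum into the part inside a \emph{core} of bounded weight and the part outside. The inside part can be learned in a constant number of ascent steps. The outside part is replaced by a fractional \emph{proxy}. Our comparison inequality has non-negative multipliers on the outside part, so the proxy only has to be a local optimum of one potential function. A constant number of greedy steps find it, and we can therefore afford to guess the marginal values of the expensive items at every step. The inequality requires that the outside part never lowers the value of a set that we use. A separate procedure enforces this by enlarging the core.

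Section~\ref{sec:rw} reviews related work and Section~\ref{sec:pre} fixes notation. Section~\ref{sec:alg} treats the SKP and Section~\ref{sec:smc} the SMC. The comparison inequality is proved in Appendix~\ref{app}.

\begin{table}[t]
\centering\small
\caption{Non-monotone submodular maximization for fixed $\eps$. Here $0.4641<\chi\le\kappa<0.4705$.}
\medskip
\begin{tabular}{lllll}
\toprule
Constraint & Reference & Ratio & Adaptivity & Queries\\
\midrule
Knapsack & \citet{Cui} & $1/8-\eps$ & $O(\log n)$ & $\tilde O(n^2)$\\
& \citet{Cui} & $1/8-\eps$ & $O(\log^2 n)$ & $\tilde O(n)$\\
& \citet{Tran} & $1/7-\eps$ & $O(\log n)$ & $\mathrm{poly}(n)$\\
& \citet{ENV} & $1/e-\eps$ & $O(\log^2n)$ & $\mathrm{poly}(n)$\\
& \citet{CGLSZ} & $\chi-\eps$ & $\mathrm{poly}(n)$ & $\mathrm{poly}(n)$\\
& Theorem~\ref{thm:fast} & $\chi-\eps$ & $O(\log n)$ & $\tilde O(n)$\\
& Theorem~\ref{thm:opt} & $\kappa-\eps$ (optimal) & $O(\log n)$ & $\mathrm{poly}(n)$\\
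\midrule
Cardinality & \citet{EN20} & $1/e-\eps$ & $O(\log n)$ & $\mathrm{poly}(n)$\\
& \citet{CCK} & $1/e-\eps$ & $O(\log^2 n)$ & $\tilde O(n)$\\
& \citet{CGLSZ} & $\chi-\eps$ & $\mathrm{poly}(n)$ & $\tilde O(n^5)$\\
& Theorem~\ref{thm:smc} & $\kappa-\eps$ (optimal) & $O(\log n)$ & $\tilde O(n)$\\
\bottomrule
\end{tabular}
\end{table}

\section{Related Work}\label{sec:rw}

\subsection{Algorithms for the SKP and the SMC}
\citet{CQ} gave a $(1-1/e-\eps)$-approximation in $O(\log n)$ rounds for the monotone SKP. Combinatorial parallel algorithms for the non-monotone case start with \citet{Ama} and \citet{Cui}. \citet{Pham} achieve $1/4-\eps$ with linearly many sequential queries. For the non-monotone SMC, the ratio $1/e-\eps$ is known in $O(\log n)$ rounds \citep{EN20}, and with nearly linear queries in $O(\log^2n)$ rounds \citep{CCK}.

\subsection{Sequential Thresholds}
For matroids, the ratio $0.401$ of \citet{BF} was improved to $4/9-\eps$ by \citet{AL} and to $2\sqrt3-3-\eps$ by \citet{AD}, using linear comparison inequalities and online optimization. Hardness for the SMC was improved to $8/17$ by \citet{FK} and to about $0.47044$ by \citet{AL}.

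The closest work is that of \citet{CGLSZ}, who characterize $\chi$ and attain it. Three ideas in our Lemma~\ref{lem:comp} appear there: a first-order balance condition that extends the symmetry gap of \citet{Von}, duality between hard instances and comparison inequalities, and a joint scaling of the small coordinates. We need a version with signs on some multipliers and with a single budget, and we prove it in full.

\subsection{Techniques We Build On}
Growing a core until it stops capturing the optimum follows \citet{BENW}. Replacing an expensive item by the cheapest one with a guessed marginal value follows \citet{EN19}. Our potential is non-oblivious in the sense of \citet{FW}. The procedure \Sel{} processes a random order in growing batches, as in \citet{BFS}, and Lemma~\ref{lem:back} is a sample-and-prune argument \citep{KMVV}. The procedure \Clo{} is related to the use of truncated subgradients in sparse submodular minimization \citep{GJS}. Items of cost $O(B/n)$ are also set apart by \citet{Cui}.

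\section{Preliminaries}\label{sec:pre}

Let $f\colon2^\N\to\mathbb R_{\ge0}$ be submodular, with $|\N|=n$. We write $f(X\mid A)=f(A\cup X)-f(A)$, $r_+=\max\{r,0\}$ and $r_-=\max\{-r,0\}$. Each item has a cost $0<c(u)\le B$, and the SKP asks for $\OPT=\max\{f(S):c(S)\le B\}$. Any set may be queried. The queries of a round may depend only on the answers from earlier rounds. Ratios are in expectation, while bounds on rounds and queries hold on every run.

\begin{definition}[Thresholds]
The constant $\kappa$ is the supremum of the ratios achieved for the SMC by randomized algorithms with polynomially many queries and unrestricted adaptivity. The constant $\chi$ is defined in the same way for partition matroid constraints.
\end{definition}

A cardinality constraint is a partition matroid, so $\chi\le\kappa$. It is known that $\chi\ge2\sqrt3-3$ \citep{AD} and $\kappa<0.4705$ \citep{AL}, and that $\chi$ is also the threshold for general matroids \citep{CGLSZ}. Our proofs use only the definition.

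The random set $R(x)$ contains each $u$ independently with probability $x_u$, and $F(x)=\E f(R(x))$. A smooth function is \emph{DR-submodular} if all its second partial derivatives are non-positive. This holds for $F$ and is preserved by affine substitutions with non-negative coefficients.

\begin{lemma}\label{lem:facts}
\begin{enumerate}
\item[(a)] If a random set $X$ contains each item outside $A$ with probability at most $p$, then $\E f(A\cup X)\ge(1-p)f(A)$.
\item[(b)] If $X_1,X_2,\dots$ are disjoint, then $\sum_lf(X_l\mid A)_-\le f(A)$.
\item[(c)] If $x_u\le1-p$ for all $u\in U$, then $\sum_{u\in U}\E f(u\mid R(x)-u)_-\le F(x)/p$.
\item[(d)] Given $x$ and disjoint groups of items with positive weights, one can sample $X$ with $\E f(X)\ge F(x)$ without queries, so that in each group the weight of $X$ exceeds that of $x$ by at most the weight of one item. In a group with unit weights and mass at most $1$, $X$ has at most one item.
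\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) is due to \citet{BFNS}. For (b), add to $A$ all $X_l$ with negative marginal value and use $f\ge0$. For (c), apply (b) to the single items outside $R(x)$, and note that the event $u\notin R(x)$ is independent of $R(x)-u$. Part (d) is pipage rounding \citep{CCPV}. The function $F$ is convex along any direction that trades weight between two items, so unbiased random trades leave at most one fractional item per group. That item is then rounded independently.
\end{proof}

We assume that $1/\eps\ge10$ is an integer and that $n\ge4/\eps$, since otherwise we can query all sets. Constants in $O(\eps)$ are absolute, and we rescale $\eps$ at the end. To \emph{guess} a value means to try all its possibilities in parallel branches. Every algorithm returns the best feasible candidate found in any branch.

\section{Approximation Algorithms}\label{sec:alg}

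We first give a selection procedure and use it to normalize the instance. We then describe \Clo, the comparison inequality and \Pro, and combine them in Section~\ref{sec:skp}.

\subsection{The Select Procedure}

The input consists of a set $U$ with weights $w_u\in(0,2]$, scores $G_u(V)$ that are non-increasing in the set $V$, a threshold $\rho$, a capacity $b$ and a precision $\zeta\in(0,1)$.

\paragraph{Algorithm 1: $\Sel(U,G,\rho,b)$.}
\begin{enumerate}
\item Give each $u\in U$ an independent uniform time $\tau_u\in[0,1]$. Cut $[0,1]$ at the points $(\zeta/n)(1+\zeta)^i$, $i\ge0$. The items in one piece form a batch. Set $V=\emptyset$.
\item Take the batches in order. Evaluate $G_u(V)$ for all items of the batch in parallel. Then scan those with score at least $\rho w_u$ in order of time, adding each to $V$ if $w(V)<b$.
\end{enumerate}

Let $V_{<u}$ be the set selected before time $\tau_u$. A selected item is \emph{good} if $G_u(V_{<u})\ge\rho w_u$, and \emph{bad} otherwise.

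\begin{lemma}\label{lem:sel}
\Sel{} has $O(\zeta^{-1}\log(n/\zeta))$ batches and evaluates each score once. Its output has $w(V)<b+2$. If $w(V)<b$, every unselected item failed its test. The expected weight of the bad items is at most $\zeta(b+4)$.
\end{lemma}
\begin{proof}
Only the last claim needs proof. Fix $u$ and the times of all other items. Until time $\tau_u$, the run agrees with the run without $u$. Let $d$ be the supremum of the times at which the latter run has weight below $b$ and gives $u$ a score of at least $\rho w_u$ (with $d=0$ if there are none). If $\tau_u<d$, then $u$ is selected and good. If $u$ is bad, then $\tau_u\ge d$ and the batch of $u$ starts no later than $d$. Hence $\tau_u\in[d,(1+\zeta)d]$ or $\tau_u\le\zeta/n$. This gives $\Pr[u\text{ bad}]\le\zeta\Pr[u\text{ good}]+\zeta/n$. Multiply by $w_u$ and sum.
\end{proof}

\subsection{Normalizing the Instance}\label{sec:norm}

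The best set with at most one item has value between $\OPT/(n+1)$ and $\OPT$. After guessing one of $O(\log n)$ scalings, we may thus assume $1/2\le\OPT\le1$.

For a scale $\theta\ge0$, call $u$ \emph{small} if $c(u)\le\theta$ and \emph{large} otherwise. Put $w^0_u=\min\{1,c(u)/\theta\}+1/n$, where the minimum is $1$ if $\theta=0$. We want a scale at which some near-optimal set has bounded weight and leaves a little slack.

\begin{lemma}\label{lem:scale}
One round of $O(n)$ queries yields a random list $\Theta$ of $O_\eps(\log n)$ scales for which there are $\theta\in\Theta$ and a set $O$ with
\[c(O)\le B-16\theta,\qquad w^0(O)\le33/\eps,\qquad\E f(O)\ge\OPT-4\eps.\]
\end{lemma}
\begin{proof}
Sort the items of cost at most $B/n$ by increasing cost. Together they are feasible. Let $Z$ contain each of them independently with probability $\eps$, and let $\mu_u$ be the positive part of the marginal value of $u$ with respect to the items of $Z$ before $u$. The items of $Z$ with $\mu_u>0$ have value at least $\mu(Z)$, so $\eps\,\E\sum_u\mu_u=\E\mu(Z)\le1$. Thus $\sum_u\mu_u\le\eps^{-2}$ with probability at least $1-\eps$. If this fails, take $\theta=0$ and $O=\emptyset$.

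A \emph{breakpoint} is an item at which the running sum of $\mu$ first reaches one of $\eps,2\eps,\dots,\eps^{-2}$. Let $\Theta$ consist of $0$ and the powers of two within a factor $32n$ of $B$ or of the cost of a breakpoint.

Rank the items of an optimal set by decreasing cost and split them by rank modulo $1/\eps$. By submodularity, deleting one of these classes, say class $i\in\{1,\dots,1/\eps\}$, leaves a set $O_1$ with $f(O_1)\ge\OPT-\eps$. Put $S=B-c(O_1)$, which is at least the cost of the deleted class. Call the items of rank below $i$ the \emph{head} and the rest of $O_1$ the \emph{tail}. The head has fewer than $1/\eps$ items. Each tail item costs at most $S$, and the tail costs at most $S/\eps$ in total.

Suppose that $S\ge B/n$, or that some breakpoint has cost in $[S/(20n),S]$. Then the power of two $\theta\in(S/32,S/16]$ lies in $\Theta$, and we take $O=O_1$.

Otherwise let $P$ be the prefix ending at the last breakpoint of cost $c^*<S/(20n)$. Let $P'$ be the remaining items of cost at most $S$. No breakpoint lies in $P'$, so $\mu(P')\le\eps$. Let $O$ consist of the head and $(O_1\cup Z)\cap P$, and let $\theta$ be the power of two in $(nc^*/2,nc^*]$. If there is no such breakpoint, take $P=\emptyset$ and $\theta=0$. Since $c(P)\le2\theta$ and $S\ge20\theta$, the first two claims hold.

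Let $Z'$ be the items of $Z$ of cost at most $S$. Adding the items of $(O_1\cup Z)\cap P'$ to $O$ in order shows that $f(O_1\cup Z')\le f(O)+\eps$. So in both cases $f(O)\ge f(O_1)-f(Z'\mid O_1)_--\eps$. The set $Z'$ is distributed as one class of a random partition of a fixed set into $1/\eps$ classes. By Lemma~\ref{lem:facts}(b), $\E f(Z'\mid O_1)_-\le\eps$.
\end{proof}

Next we bound all marginal values. Put $L=\eps^{-2}$. Let $U$ contain each small item independently with probability $\eps$. Let $Y=\Sel(U,f(u\mid\cdot),L,1)$, with weights $w^0$ and $\zeta=\eps/10$. For $u\notin Y$ define $w_u=\max\{w_u^0,f(u\mid Y)/L\}$.

\begin{lemma}\label{lem:back}
For $\theta$ and $O$ as in Lemma~\ref{lem:scale}, we have $c(Y)\le3\theta$ and $\E f(O\cup Y)\ge(1-\eps)f(O)$. With probability at least $1-2\eps$, $\sum_{u\notin Y}(w_u-w_u^0)\le1$.
\end{lemma}
\begin{proof}
The first two claims follow from Lemmas~\ref{lem:sel} and~\ref{lem:facts}(a). The good items form a feasible set, so $\sum_{u\text{ good}}f(u\mid Y_{<u})\le1$ and their weight is at most $1/L$. By Lemma~\ref{lem:sel} and Markov's inequality, the capacity is reached with probability at most $\eps$.

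For small $u$, let $Y^u$ be the output of the run on $U-u$. Let $X_u=f(u\mid Y^u)$ if this is at least $Lw^0_u$ and $w^0(Y^u)<1$, and let $X_u=0$ otherwise. If $X_u>0$ and $u\in U$, then $u$ is good and $f(u\mid Y_{<u})\ge X_u$. Hence $\eps\sum_u\E X_u\le1$. When the capacity is not reached, only small items outside $U$ can have $w_u>w_u^0$, and for them $w_u-w_u^0\le X_u/L$. Markov's inequality finishes the proof.
\end{proof}

From now on we replace $f$ by $f(Y\cup\cdot)$ and remove $Y$ from $\N$ and $O$. A set is feasible if its union with $Y$ is. Put $W=130/\eps$. For the right guesses, and on the event of Lemma~\ref{lem:back}, the following hold.
\begin{enumerate}
\item[(N1)] $1/n\le w_u\le2$, large items have $w_u\ge1$, $f(\emptyset)\le1$, and $f(u\mid X)\le Lw_u$ for all $u$ and $X$.
\item[(N2)] $w(O)\le W$.
\item[(N3)] A set is feasible if its large items cost no more than those of $O$, and its small items weigh at most $9$ more than those of $O$.
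\end{enumerate}
For (N3), note that small items have $c(u)\le\theta w_u$, and that $\theta w$ exceeds $c$ by at most $2\theta$ on the small items of $O$. So we use at most $(3+2+9)\theta$ of the slack.

We abandon any guess that violates (N1). Since $f(O)\le1$, an event of probability $O(\eps)$ affects $\E f(O)$ by $O(\eps)$. To prove a ratio $\alpha-O(\eps)$, it therefore suffices to reach expected value $\alpha f(O)-O(\eps)$ under (N1)--(N3).

\subsection{The Close Procedure}

Given a set $D$, we want to collect the items that can lower $f(D)$, including those that do so only jointly. For a precision $\beta\in(0,1)$, put $\ell_0=(L+2)/\beta$ and $\nu=\beta/(2\ell_0^2)$.

\paragraph{Algorithm 2: $\Clo(D,\beta)$.} Set $D'=D$ and $x_u=1$ for all $u$. Repeat $\lceil2\ln(2n^2)/(\nu\beta)\rceil$ times, then return $D'$:
\begin{enumerate}
\item Sort $\N\setminus D'$ by decreasing $x_u$. Add to $D'$ the prefix $P$, possibly empty, that minimizes $f(D'\cup P)+\beta w(P)$.
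\item For each remaining $u$, let $D'_u$ consist of $D'$ and the items before $u$. Put $\ell_u=f(u\mid D'_u)/w_u+\beta$ and multiply $x_u$ by $1-\nu\ell_u$.
\end{enumerate}
Each repetition is one round of at most $n+1$ queries.

\begin{lemma}\label{lem:close}
We have $w(D')\le w(D)+f(D)/\beta$. Every $Q\subseteq\N\setminus D'$ has a random subset $Q'$ with $\E w(Q\setminus Q')\le\beta w(Q)$ and $\E f(Q'\mid D)\ge-2\beta w(Q)$.
\end{lemma}
\begin{proof}
The quantity $f(D')+\beta w(D')$ never increases, which gives the first claim. Since $\ell_u\le L+1$, all $x_u$ stay positive. By the choice of $P$, all prefix sums of $w_u\ell_u$ are non-negative. Summation by parts gives $\sum_uw_u\ell_ux_u\ge0$. So $\sum_{u\notin D'}w_ux_u$ never increases, and $x_u\le2n^2$ at the end for every $u\notin D'$.

Fix such a $u$ and put $\ell'_u=\max\{\ell_u,-\ell_0\}$. Then $\ln(1-\nu\ell_u)\ge-\nu\ell'_u-\nu^2\ell_0^2$. Summing over the repetitions shows that the average of $\ell'_u$ is at least $-\beta$. As $\ell'_u\le L+1$, the fraction of repetitions with $\ell_u<-\ell_0$ is at most $(L+2)/\ell_0=\beta$.

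Choose a repetition uniformly at random and let $Q'=\{u\in Q:\ell_u\ge-\ell_0\}$. By submodularity,
\[f(Q'\mid D)\ge\sum_{u\in Q'}w_u(\ell_u-\beta)\ge\sum_{u\in Q}w_u(\ell'_u-\beta).\]
Taking expectations finishes the proof.
\end{proof}

\subsection{The Comparison Inequality}\label{sec:comp}

Fix $\Lambda,T_0\ge1$ and $\sigma\le1/10$ with $1/\sigma$ an integer. Let $m=1/\sigma-1$ and $q_j=j\sigma$ for $j\le m$. We consider functions of $a\in[0,1]$, $t\ge0$ and $x=(x^+,x^-)\in[0,1]^{2m}$. We also allow $m=0$, which omits $x$.

In our application, $a$ is the probability of adding the part of $O$ outside the core, and $t$ is the amount of its proxy. Class $j$ consists of the core items predicted to lie in $O$ with probability $q_j$. Roughly, its items in $O$ are taken at rate $x_j^+$ and the others at rate $x_j^-$. The algorithm can evaluate only points with $a=0$ and $x^+=x^-$, whereas $O$ is the point $\star=(1,0,(\mathbf1,\mathbf0))$.

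Let $\mathcal H_T$ be the convex set of smooth, non-negative, DR-submodular functions
\[H(a,t,x)=h(t,x)+a\Delta(t,x)\qquad\text{on }[0,1]\times[0,5T]\times[0,1]^{2m}\]
such that $H(0)\le\Lambda$, all first partial derivatives are at most $\Lambda$, and $H_a,H_t\ge0$. Fix independent random variables $s_1,s_2\in[1,1+\sigma]$ and $\xi_1,\dots,\xi_m\in[0,1/2]$ whose densities are smooth on $\mathbb R$, and put $s=s_1s_2$. For $t\le2T$ define
\[\tilde H(a,t,x)=\tilde h(t,x)+a\tilde\Delta(t,x)=\E\,H\bigl(a,\ s(t+\sigma),\ (1-\sigma)x+\sigma(\xi,\xi)\bigr).\]
For $y\in[0,1]^m$ we write $(t,y)$ for $(t,(y,y))$. The \emph{defects} of $H$ at $(t,y)$ are
\[e_0=\tilde\Delta-\tilde h_t,\qquad e_j=(1-q_j)\tilde h_{x_j^+}-q_j\tilde h_{x_j^-}\quad(1\le j\le m).\]
We use two kinds of \emph{region} $\mathcal R$, each with a ratio $\alpha$:
\begin{itemize}
\item The \emph{box} $\{(t,y):0\le t\le1,\ 0\le y\le q\}$, with $\alpha=\chi$.
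\item A \emph{budget region} $\{(t,y):t\ge0,\ y\in[0,1]^m,\ \omega_0t+\sum_j\omega_jy_j\le\omega_0+\sum_j\omega_jq_j\}$, with $\alpha=\kappa$. The $\omega_j$ are positive rationals such that $t\le T_0$ throughout the region.
\end{itemize}

\begin{lemma}\label{lem:comp}
There are $T\ge\max\{2,T_0\}$, $K\ge1$ and a finite set $\Gamma\subset[0,2T]\times[0,1]^m$, depending only on $\eps,\Lambda,\sigma,m,T_0$, with the following property. For each region there are multipliers $\lambda_0,\dots,\lambda_m\colon\Gamma\to\mathbb R$, with $\lambda_0\ge0$ and total absolute value at most $K$, such that every $H\in\mathcal H_T$ satisfies
\begin{equation}\label{eq:comp}
\alpha\tilde H(\star)\le\max_{\mathcal R}\tilde h+\sum_{(t,y)\in\Gamma}\sum_{j=0}^m\lambda_j(t,y)e_j(t,y)+4\eps.
\end{equation}
\end{lemma}

The reason is that a function with small defects can be turned into an instance in which no algorithm finds $\star$. Appendix~\ref{app} gives the proof.

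\subsection{The Proxy Procedure}

Let the core $C$ have weight at most a constant $M\ge W$. Put $\Lambda=10L(M+W)$ and $T_0=W+4$, choose $\sigma\le\eps/\Lambda$, and take $T,K,\Gamma$ from Lemma~\ref{lem:comp}.

\Pro{} receives a set $A$ of large core items, a set of \emph{active} small core items divided into $m$ classes, multipliers $\lambda_0$, and integers $0\le k,\bout\le W$. For $z$ supported outside $C$, let $v_{t,y}(z)$ be the random vector with coordinates
\[\begin{cases}1&\text{on }A,\\(1-\sigma)\bigl((1-\sigma)y_j+\sigma\xi_j\bigr)&\text{on the active items of class }j,\\s(t+\sigma)z_u&\text{on }u\notin C,\end{cases}\]
and $0$ elsewhere. With $R=R(v_{t,y}(z))$, define
\[\Phi(z)=\sum_\Gamma\frac{\lambda_0(t,y)}{t+\sigma}\,\E f(R),\qquad G_u(z)=\sum_\Gamma\lambda_0(t,y)\,\E\bigl[s\,f(u\mid R-u)_+\bigr].\]
The score $G_u$ is non-increasing in $z$. Without the positive part it would equal $\partial_u\Phi$.

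Put $\delta=\eps/(20W)$. We estimate $G_u$ by an average $\hat G_u$ of $O_\eps(\log n)$ samples, each lying in $[0,2KLw_u]$. In every selection each item gets its own new samples. A sample fixes $s$, $\xi$ and a uniform inclusion threshold for every item, so $\hat G_u$ is non-increasing too. In \Sel, the set at the start of the batch of $u$ and the set $V_{<u}$ do not depend on the samples of $u$. So Hoeffding's inequality applies at both sets. We call a run \emph{accurate} if all these estimates are within $\delta w_u$ and the bad items of every call of \Sel{} weigh at most $1$.

Let $\gamma$ be a sufficiently small constant with $1/\gamma$ an integer. An item is \emph{fresh} if it lies outside $C$ and has not yet been chosen in the current call and branch. To \emph{choose} $u$ is to set $z_u=\gamma^2$. Let $\mathcal G$ be the set of multiples of $\delta$ in $[0,2KL+\delta]$.

\paragraph{Algorithm 3: \Pro.} Start with $z=0$ and perform $\lceil6KT\Lambda/(\sigma\gamma\eps)\rceil$ steps as follows. Then guess a step and return the vector at its end.
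\begin{enumerate}
\item Replace $z$ by $(1-\gamma)z$.
\item For each $j=1,\dots,k$, do the following $1/\gamma$ times. Guess $g\in\mathcal G$. Choose the cheapest fresh large item with $\hat G_u(z)\ge g$, if there is one, and put it in \emph{group} $j$.
\item For $\rho\in\mathcal G$ in decreasing order, run \Sel{} on the fresh small items with scores $V\mapsto\hat G_u(z+\gamma^2\mathbf1_V)$ and threshold $\rho$, and choose its output. These calls share a total capacity of $\bout/\gamma$.
\end{enumerate}

By induction, each group has $z$-mass at most $1$, and $\sum_{u\text{ small}}w_uz_u\le\bout+1$. Hence $\langle w,z\rangle\le3W+1$. By (N1), $F(v_{t,y}(z))\le6T\Lambda$ and $0\le\Phi\le6KT\Lambda/\sigma$.

\begin{lemma}\label{lem:proxy}
Consider an accurate run. Let $Q\subseteq\N\setminus C$ have large items $o_1,\dots,o_k$, and let the weight of its small items, rounded up, be $\bout$. Suppose that no branch chooses an item of $Q$. Then some branch returns $z$ such that all items of group $j$ cost at most $c(o_j)$, and
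\[\sum_{u\in Q}G_u(z)\le\langle\nabla\Phi(z),z\rangle+3\eps.\]
\end{lemma}
\begin{proof}
Below, $C_*$ denotes constants independent of $\gamma$ and $n$. Consider a step from $z$ to $z'$. Let $V$ be the items it chooses, and let $z^{<u}\le z'$ be the vector just before $u$ is chosen.

In line 2, follow the guess with $g\le\hat G_{o_j}<g+\delta$. Then $o_j$ is eligible. So the chosen item $u$ has $c(u)\le c(o_j)$ and $G_u(z^{<u})\ge G_{o_j}(z')-5\delta$.

For line 3, suppose $\bout>0$. The capacity is reached at some threshold $\rho$, since otherwise threshold $0$ would select the small items of $Q$. These items failed the previous threshold, or $\rho$ is the first one. Either way they satisfy $G_u(z')\le(\rho+2\delta)w_u$. All good items satisfy $G_u(z^{<u})\ge(\rho-\delta)w_u$, and the bad items weigh at most $|\mathcal G|$. Combining the two lines,
\[\sum_{u\in V}G_u(z^{<u})\ge\frac1\gamma\Bigl(\sum_{u\in Q}G_u(z')-5\delta k-3\delta\bout\Bigr)-C_*.\]

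By multilinearity, $\Phi(z')-\Phi((1-\gamma)z)=\gamma^2\sum_{u\in V}\partial_u\Phi(z^{<u})$. The difference $G_u-\partial_u\Phi$ consists of negative parts and is non-decreasing in $z$. If $5T\gamma^2\le1/2$, Lemma~\ref{lem:facts}(c) at $z'$ bounds its sum over $V$ by $24KT\Lambda$. For small $\gamma$ we obtain
\[\Phi(z')-\Phi((1-\gamma)z)\ge\gamma\Bigl(\sum_{u\in Q}G_u(z')-\eps\Bigr).\]

In $\Phi(rz')$ the factor $r$ only rescales $s$, which has a smooth density. So the second derivative in $r\in[1/2,1]$ has absolute value at most $C_*$, and for small $\gamma$
\[\Phi(z')-\Phi((1-\gamma)z')\le\gamma\bigl(\langle\nabla\Phi(z'),z'\rangle+\eps\bigr).\]
If the claimed inequality failed after every step, $\Phi((1-\gamma)z)$ would grow by more than $\gamma\eps$ per step. This contradicts the bound on $\Phi$.
\end{proof}

\subsection{The Algorithm for the SKP}\label{sec:skp}

We learn the core part of $O$ by gradient ascent. One obstacle remains: a proxy can make the marginal values of some core items very negative compared with their weights. We flag these items and leave them out of the gradient. Put
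\[\eta=\frac\eps{4T_0},\qquad T_1=5T+\frac{6T\Lambda}\eta,\qquad K_1=\frac{2T_1\Lambda L}{\sigma\eps^2},\qquad I=\bigl\lceil(KK_1M/\eps)^2\bigr\rceil,\]
and require also $T_1\gamma^2\le1/2$.

Given $z$, let the random set $X_0$ contain $A$, each active item with probability $1-\sigma$, and each $u\notin C$ with probability $T_1z_u$, independently. An active item $u$ is \emph{flagged} if $f(u\mid X_0-u)<-K_1w_u$. Let $\pi_u$ be the probability of this event. Since $\E f(X_0)\le2T_1\Lambda$, Lemma~\ref{lem:facts}(c) gives
\begin{equation}\label{eq:flag}
\sum_uw_u\pi_u\le\eps^2/L.
\end{equation}
We generate $R=R(v_{t,y}(z))$ by thinning $X_0$. Keep $A$, keep items of class $j$ with probability $(1-\sigma)y_j+\sigma\xi_j$, and keep items outside $C$ with probability $s(t+\sigma)/T_1$. For active $u$ of class $j$, define
\[g_u=(1-\sigma)\sum_\Gamma\lambda_j(t,y)\,\E\bigl[\mathbf1\{u\in X_0\text{ and }u\text{ is not flagged}\}\,f(u\mid R-u)\bigr].\]
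For inactive items put $g_u=\pi_u=0$. As $R\subseteq X_0$, each sample of $g_u$ has absolute value at most $KK_1w_u$. We estimate $g_u$ and $\pi_u$ from $O_\eps(\log n)$ samples. In an accurate run we now also require $|\hat g_u-g_u|\le\eps w_u/M$ and $|\hat\pi_u-\pi_u|\le\eps^2/(LM)$.

\paragraph{Algorithm 4: $\Pha(C)$.} Guess a set $A$ of large items of $C$ and integers $k,\bin,\bout\in[0,W]$. Let $\mathcal P$ be the set of vectors $p$ on the small items of $C$ with $\sigma\le p_u\le1-\sigma$ and $\langle w,p\rangle\le\bin+1$. Start with $p=\sigma\mathbf1$ and all these items active. Perform $I$ iterations:
\begin{enumerate}
\item Put $u$ in class $j(u)=\lfloor p_u/\sigma\rfloor$. In \emph{box mode}, let $\mathcal R$ be the box. In \emph{budget mode}, let $\mathcal R$ be the budget region in which $\omega_0=\bout+1$ and $\omega_j$ is the least multiple of $1/m$ exceeding the weight of class $j$. Take the multipliers of $\mathcal R$.
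\item Obtain $z$ from \Pro.
\item For each $(t,y)\in\mathcal R$ whose coordinates are multiples of $\eps/(2\Lambda(m+1))$, create a candidate. To do so, draw $v_{t,y}(z)$, multiply its coordinates outside $A$ by $1-3\sigma$, and round by Lemma~\ref{lem:facts}(d). The small items form one group with weights $w$, and the $k$ groups of \Pro{} have unit weights.
\item Add $\hat g_u/(w_uKK_1\sqrt I)$ to each $p_u$ and project onto $\mathcal P$ in the norm $(\sum_uw_up_u^2)^{1/2}$. Permanently deactivate every item whose estimates $\hat\pi_u$ so far sum to more than $\eps I$.
\end{enumerate}
Let $D$ consist of $C$ and all items chosen by \Pro{} in any branch. Return the new core $C'=\Clo(D,\eta/(2LW))$.

\medskip
In budget mode, $\sum_j\omega_jq_j\le\langle w,p\rangle+1\le\bin+2$, so $t\le T_0$ on $\mathcal R$, as required. Only $O_\eps(1)$ different regions occur.

\begin{lemma}\label{lem:phase}
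Consider an accurate run of \Pha, and put $O'=O\setminus(C'\setminus C)$. In budget mode, assume that $C$ contains all large items of $O$. Then some candidate is always feasible and has expected value at least $\alpha f(O')-O(\eps)$ over the randomness of line 3.
\end{lemma}
\begin{proof}
Let $A$ be the large items of $O\cap C$, let $O_{\rm in}$ be its small items, and let $\bin=\lceil w(O_{\rm in})\rceil$. No item of $Q=O\setminus C'$ is ever chosen. So we may take $k$ and $\bout$ from $Q$ and follow the branch of Lemma~\ref{lem:proxy} in every iteration. Let $Q'\subseteq Q$ be the random set of Lemma~\ref{lem:close}. Put $o=\sigma\mathbf1+(1-2\sigma)\mathbf1_{O_{\rm in}}$, which lies in $\mathcal P$.

\emph{The function $H$.} Fix an iteration and put $o'_u=o_u+q_{j(u)}-p_u\in[o_u-\sigma,o_u]$. Draw $X_0$ and $Q'$ independently. Given these, form a set $X\supseteq A$ by the following independent choices:
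\begin{itemize}
\item an unflagged item of $X_0$ in class $j$ is included with probability $o'_ux_j^++(1-o'_u)x_j^-$;
\item a flagged item of $X_0$ in class $j$ is included with probability $q_jx_j^++(1-q_j)x_j^-$;
\item an item of $X_0\setminus C$ is included with probability $t/T_1$;
\item the whole set $Q'$ is included with probability $a$.
\end{itemize}
Define $H(a,t,x)=\E f(X)+\eta(a+t)$. Treating $Q'$ as one item shows that $H$ is DR-submodular and affine in $a$. The upper bounds required in $\mathcal H_T$ follow from (N1). Since $X\setminus Q'\subseteq D$, we have $H_a\ge\E f(Q'\mid D)+\eta\ge0$. The function $\E f(X)$ is concave and non-negative for $t\in[0,T_1]$, and it is at most $6T\Lambda$ for $t\le5T$. Its slope there is thus at least $-6T\Lambda/(T_1-5T)=-\eta$. Hence $H\in\mathcal H_T$.

\emph{The defects.} When $x^+=x^-$, flags do not affect the distribution of $X$. Therefore
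\[\tilde h(t,y)=\E F(v_{t,y}(z))+\eta(t+\sigma)\E s,\qquad\tilde\Delta(t,y)\le\sum_{u\in Q}\E f(u\mid R)_++\eta.\]
As $s\ge1$ and $\lambda_0\ge0$, Lemma~\ref{lem:proxy} gives
\[\sum_\Gamma\lambda_0e_0\le\sum_{u\in Q}G_u(z)-\langle\nabla\Phi(z),z\rangle\le3\eps.\]
Moving $(x_j^+,x_j^-)$ in the direction $(1-q_j,-q_j)$ leaves flagged items unchanged. It changes the probability of an unflagged item at rate $o'_u-q_j=o_u-p_u$. Hence $\sum_\Gamma\sum_{j\ge1}\lambda_je_j=\langle g,o-p\rangle$.

In our norm, $\mathcal P$ has diameter at most $\sqrt M$, and $(\hat g_u/w_u)_u$ has length at most $KK_1\sqrt M$. The regret bound for projected gradient ascent \citep{Zin} shows that $\langle\hat g,o-p\rangle$ averages at most $KK_1M/\sqrt I\le\eps$ over the iterations. Replacing $\hat g$ by $g$ adds at most $\eps$. So \eqref{eq:comp} yields, for the averages over the iterations,
\begin{equation}\label{eq:avg}
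\alpha\operatorname{avg}\tilde H(\star)\le\operatorname{avg}\max_{\mathcal R}\tilde h+9\eps.
\end{equation}

\emph{The value at $\star$.} Let $X$ be the random set that defines $\tilde H(\star)$ in a uniformly random iteration. The deactivation rule gives $\operatorname{avg}\pi_u\le3\eps$. So each item outside $O'$ lies in $X$ with probability at most $2\sigma+3\eps$. By Lemma~\ref{lem:facts}(a), $\E f(X\cup O')\ge f(O')-O(\eps)$.

By \eqref{eq:flag} and accuracy, the items that are ever deactivated weigh at most $2\eps/L$. An active item of $O_{\rm in}$ is missing from $X$ with probability at most $4\sigma+\pi_u$. Also $\E w(Q\setminus Q')\le\eps/L$. Thus $L\,\E w(O'\setminus X)=O(\eps)$, and (N1) gives
\[\operatorname{avg}\tilde H(\star)\ge\E f(X)\ge\E f(X\cup O')-L\,\E w(O'\setminus X)\ge f(O')-O(\eps).\]

\emph{Rounding.} Let $(t,y)\in\mathcal R$. After the scaling in line 3, the fractional weight of the small items is at most $\bin+\bout+5$ in either mode. Indeed, the inequalities of $\mathcal R$ allow at most $(\bin+2)+(\bout+1)$, and the two shifts by $\sigma$ add at most $1$ each. Rounding adds at most $2$, and $\bin+\bout$ exceeds the weight of the small items of $O$ by at most $2$.

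In box mode, each group of large items has mass at most $(1-3\sigma)(1+\sigma)^3\le1$. So group $j$ contributes at most one item, of cost at most $c(o_j)$. In budget mode $k=0$. By (N3), all candidates of our branch are feasible.

Rounding a maximizer of $\tilde h$ down to the grid loses at most $\eps$, and the term $\eta(t+\sigma)\E s$ is at most $\eps$. The scaling retains a fraction $1-3\sigma$ of the value, by concavity along non-negative directions and $f\ge0$. Now \eqref{eq:avg} and Lemma~\ref{lem:facts}(d) prove the claim.
\end{proof}

The full algorithm normalizes the instance as in Section~\ref{sec:norm}. It then runs $LW/\eps$ phases, each on the core returned by the previous one.

\begin{theorem}\label{thm:fast}
For every fixed $\eps>0$, the non-monotone SKP has a randomized algorithm that returns a feasible set $S$ with $\E f(S)\ge(\chi-\eps)\OPT$, using $O_\eps(\log n)$ rounds and $O_\eps(n\log^3n)$ queries.
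\end{theorem}
\begin{proof}
Use box mode and start with $C=\emptyset$. Suppose that a phase starts with a bound $M$ that depends only on $\eps$. Its core has at most $M$ large items, so it has $O_\eps(1)$ branches. Each branch chooses items of total weight $O_\eps(1)$. By (N1) and Lemma~\ref{lem:close}, the next core again has a weight bound that depends only on $\eps$.

These bounds do not depend on the precision $\zeta$ used in \Pro{} or on the number of samples. We may thus choose $\zeta$ small and take $O_\eps(\log n)$ samples so that all phases are accurate with probability at least $1-\eps$. This follows from Lemma~\ref{lem:sel}, the inequalities of Markov and Hoeffding, and a union bound.

The sets $C'\setminus C$ of different phases are disjoint. By (N2), some phase has $w(O\cap(C'\setminus C))\le\eps/L$, and then $f(O')\ge f(O)-\eps$ by (N1). Lemma~\ref{lem:phase} gives expected value $\chi f(O)-O(\eps)$, as required.

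For one normalized instance, there are $O_\eps(1)$ calls of \Sel{} and \Clo{} and $O_\eps(1)$ further estimation rounds. Each takes $O_\eps(\log n)$ rounds and $O_\eps(n\log n)$ queries. The $O_\eps(\log^2n)$ guesses of the scaling and of $\theta$ run in parallel.
\end{proof}

\begin{theorem}\label{thm:opt}
For every fixed $\eps>0$, the non-monotone SKP has a randomized $(\kappa-\eps)$-approximation with $O_\eps(\log n)$ rounds and $O_\eps(n^{O(1/\eps)})$ queries. No algorithm with polynomially many queries has a ratio above $\kappa$.
\end{theorem}
\begin{proof}
Guess the at most $W$ large items of $O$, use them as the first core, and run in budget mode. The proof of Theorem~\ref{thm:fast} then applies with $\alpha=\kappa$. The second statement holds because the SMC is a special case of the SKP.
\end{proof}

\section{Extensions for Cardinality Constraint}\label{sec:smc}

Theorem~\ref{thm:opt} spends its extra queries only on large items. Under a cardinality constraint they can be avoided.

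\begin{theorem}\label{thm:smc}
For every fixed $\eps>0$, the non-monotone SMC has a randomized $(\kappa-\eps)$-approximation with $O_\eps(\log n)$ rounds and $O_\eps(n\log^3n)$ queries. The same holds for the SKP if all costs are at most $c_0\eps B$, for an absolute constant $c_0>0$.
\end{theorem}
\begin{proof}
Suppose first that all costs are at most $\eps B/128$. In the proof of Lemma~\ref{lem:scale}, the head costs at most $B/128$ and the tail at most $S/\eps$. So $S\ge\eps B/4\ge B/n$, and $\theta>S/32\ge\eps B/128$. No item is large, and we can use budget mode with an empty first core. This also covers unit costs with $B\ge128/\eps$.

For unit costs with $B<128/\eps$, take $\theta=0$ and let $O$ be optimal. Then (N1)--(N3) hold and no item is small, so we may take $m=0$. The box $\{0\le t\le1\}$ is now itself a budget region. Hence Lemma~\ref{lem:comp} holds for it with $\alpha=\kappa$, and box mode achieves $\kappa-O(\eps)$.
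\end{proof}

\section{Conclusions}

The optimal ratio for the non-monotone SKP equals that for the SMC, and it can be approached in $O(\log n)$ rounds. With nearly linear query complexity we reach this ratio for the SMC and for small costs, but only $\chi$ for arbitrary costs. We do not know whether $\chi=\kappa$. It also remains open to obtain a moderate dependence on $\eps$ and to close the $\log\log n$ gap in the number of rounds.

\appendix
\section{Proof of Lemma~\ref{lem:comp}}\label{app}

We first show that there are $T$ and $\delta_0>0$ for which the following holds.

\medskip\noindent\textbf{Claim.} \emph{If $H\in\mathcal H_T$ has $e_0\le\delta_0$ and $|e_j|\le\delta_0$ for all $j\ge1$ throughout $[0,2T]\times[0,1]^m$, then $\alpha\tilde H(\star)\le\max_{\mathcal R}\tilde h+4\eps$.}
\medskip

Constants $C_0$ depend only on $\eps,\Lambda,\sigma,T_0$. Constants $C_1$ may also depend on $T$. None depends on $H$ or on the region.

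\paragraph{Step 1: derivative bounds.} In the definition of $\tilde H$, the derivative along the all-ones direction of $x$ can be moved onto the density of $\xi$. Likewise, $(t+\sigma)\partial_t$ can be moved onto the density of $s_1$ or $s_2$. We have $0\le\Delta\le\Lambda$, and all $x$-derivatives of $\tilde\Delta$ are non-positive, so a bound on their sum bounds each of them. Hence
\begin{equation}\label{eq:delta}
|\tilde\Delta_{x_i}|\le C_0,\qquad|\tilde\Delta_t|\le C_0/(t+\sigma).
\end{equation}

The average uses only $x$-coordinates up to $1-\sigma/2$. There, concavity and non-negativity bound all first derivatives of $H$ in absolute value by $C_1$. Applying the previous argument to these derivatives bounds all second derivatives of $\tilde H$ by $C_1$. This needs only $s_1$ and $\xi$, so one more $t$-derivative can be moved onto $s_2$. Thus the second derivatives of $\tilde h_t$ are also bounded by $C_1$. In particular, the defects are $C_1$-Lipschitz.

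Put $\beta_0=\eps/T_0$ and require $\delta_0\le\beta_0$. In Steps 2--4, $h$ stands for $\tilde h+2\beta_0t$ and $\Delta$ for $\tilde\Delta$. Then $h_t-\Delta\ge\beta_0$ whenever $x^+=x^-$.

\paragraph{Step 2: making $a$ look like $t$.} Fix a smooth convex function $\varrho\ge0$ with $0\le\varrho'\le1$ and $\varrho(r)=r$ for $r\ge\beta_0$. Put $\rho=\varrho(h_t-\Delta)$. The function $\Delta+\rho$ is non-decreasing in both $\Delta$ and $h_t$, so it is non-increasing in $(t,x)$.

Fix a smooth, concave, non-decreasing $\tau_1$ that is the identity on $[0,1]$ and constant on $[2,\infty)$. Put $\tau(t)=T\tau_1(t/T)$ and $\phi(a)=\nu(1-e^{-a/\nu})$, where $\nu>0$ is chosen below. For all $t\ge0$ define
\[J(a,t,x)=h(\tau,x)+\tau'\,\bigl[a\Delta(\tau,x)+\phi(a)\rho(\tau,x)\bigr].\]
Then $J\ge0$ and $J(\star)\ge\tilde H(\star)$. For $t\le T$ we have $J(0,t,x)=h(t,x)$, and for $t\ge2T$ the function $J$ depends only on $x$.

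The derivative $J_a=\tau'[(1-\phi')\Delta+\phi'(\Delta+\rho)]$ is non-increasing in all variables. Here we use $\Delta\ge0$. So all second derivatives involving $a$ are non-positive. The term containing $\phi$ contributes at most $C_1\nu$ to the others. Without that term, they are
\begin{align*}
J_{x_ix_l}&=h_{x_ix_l}+a\tau'\Delta_{x_ix_l}\le0,\\
J_{tx_i}&=\tau'(h_{tx_i}+a\tau'\Delta_{tx_i})+a\tau''\Delta_{x_i}\le C_0/T,\\
J_{tt}&=\tau''h_t+\tau'^2(h_{tt}+a\tau'\Delta_{tt})+a\tau'''\Delta+3a\tau'\tau''\Delta_t\le C_0/T^2.
\end{align*}
These bounds use $a\tau'\in[0,1]$, $h_t\ge0$ and \eqref{eq:delta}, together with $\tau\ge T$ wherever $\tau''\ne0$. Finally, at every point with $a=0$ and $x^+=x^-$,
\begin{equation}\label{eq:bal}
J_a=J_t,\qquad\bigl|(1-q_j)J_{x_j^+}-q_jJ_{x_j^-}\bigr|\le\delta_0.
\end{equation}

\paragraph{Step 3: exact agreement near the visible points.} We adapt the cutoff of \citet{Von}. Put $\bar t=a+t$ and $\bar x_j=q_jx_j^++(1-q_j)x_j^-$, and let $\Pi(a,t,x)=(0,\bar t,(\bar x,\bar x))$. This linear map has entries in $[0,1]$. With $\Sigma=\sum_j\bar x_j$, define
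\[\Psi=K_0\bigl(1-e^{-\bar t/T}\bigr)(m+1-\Sigma)+\eps\bigl(1-\Sigma^2/(m+1)^2\bigr),\qquad K_0=4e^3C_0/\sigma,\]
where $C_0$ is the constant of Step 2. The function $\Psi$ is non-negative and DR-submodular, and $\Psi\circ\Pi=\Psi$. Its $(x,x)$ second derivatives are at most $-2\eps\sigma^2/(m+1)^2$. For $\bar t\le3T$, those within $\{a,t\}$ are at most $-4C_0/T^2$, and those between $\{a,t\}$ and $x$ are at most $-4C_0/T$. Now fix $T\ge\max\{2,T_0\}$ with $K_0(m+1)T_0/T\le\eps$. Then $\Psi\le2\eps$ for $\bar t\le T_0$.

Let $\vartheta(\bar t)\in[0,1]$ be smooth, equal to $1$ for $\bar t\le2T+1$ and to $0$ for $\bar t\ge3T$. Put
\[d=\bigl\|\bigl(\vartheta(\bar t)a,\ x-(\bar x,\bar x)\bigr)\bigr\|_2,\qquad E=J\circ\Pi-J.\]
Taylor expansion at $\Pi(a,t,x)$ and \eqref{eq:bal} give
\[|E|\le C_2(d^2+\delta_0d),\qquad\|\nabla E\|\le C_2(d+\delta_0),\]
where constants $C_2$ may also depend on $\nu$. For $\bar t\ge2T+1$ these bounds hold because $J$ depends only on $x$. For $0<d\le1$, the first and second derivatives of $d$ are bounded by $C_2$ and $C_2/d$, respectively.

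For any $\beta>0$ there are $d_0>0$ and a smooth $\psi\colon[0,\infty)\to[0,1]$ with $\psi=1$ on $[0,d_0]$, $\psi=0$ on $[1/2,\infty)$, and $|d\psi'(d)|,|d^2\psi''(d)|\le\beta$. Indeed, take a fixed smooth step in the variable $\ln(2d)/\ln(2d_0)$ and make $d_0$ small. Put $\delta_0=\min\{d_0,\beta_0\}$ and
\[\hat J=J+\psi(d)E+\Psi.\]
By the product rule, the Hessian of $J+\psi(d)E$ is a convex combination of those of $J$ and $J\circ\Pi$, up to an error of $C_2\beta$ per entry. Its entries involving $a$ or $t$ vanish for $\bar t\ge3T$. By Step 2, its entries within $\{a,t\}$, between $\{a,t\}$ and $x$, and within $x$ are at most $C_0/T^2$, $2C_0/T$ and $0$, respectively, plus $4C_1\nu+C_2\beta$. Choose first $\nu$ and then $\beta$ small. Then $\Psi$ outweighs all these entries, and $\hat J$ is DR-submodular.

Moreover, $\hat J\ge0$. Since $d\ge1$ at $\star$, we have $\hat J(\star)\ge\tilde H(\star)$. Whenever $d\le d_0$, we have $\hat J=J\circ\Pi+\Psi$.

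\paragraph{Step 4: the hard instance.} For the box put all $\omega_j=1$. Fix a positive rational $q_0\le d_0/(12T)$, and let $N$ be large and suitably divisible. Block $0$ has $\omega_0N/q_0$ items, and block $j\ge1$ has $\omega_jN$ items. In each block $j\ge0$, mark a uniformly random fraction $q_j$ of the items.

For a set $S$, let $a$ and $t$ be its numbers of marked and unmarked items in block $0$, divided by $\omega_0N$. Let $x_j^+$ and $x_j^-$ be the fractions of the marked and unmarked items of block $j$ that it contains. Then $S\mapsto\hat J(a,t,x)$ is non-negative and submodular, and the values $\bar t$ and $\bar x$ do not depend on the marks.

The condition $(\bar t,\bar x)\in\mathcal R$ is a partition matroid constraint for the box, and a cardinality constraint for a budget region. The marked set is feasible and has value $\hat J(\star)$.

For a fixed $S$, Hoeffding's inequality for sampling without replacement gives $d\le d_0$ with probability $1-e^{-\Omega(N)}$. Here we use that $\E a=q_0\bar t\le d_0/4$ if $\bar t\le3T$, and that $\vartheta=0$ otherwise. Run an algorithm with polynomially many queries on the answers $J\circ\Pi+\Psi$, which do not depend on the marks. With probability $1-o(1)$, all its queries and its output have $d\le d_0$. It then behaves identically on the true instance, and its output has value at most
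\[\max_{\mathcal R}\tilde h+2\beta_0T_0+2\eps=\max_{\mathcal R}\tilde h+4\eps.\]
The function $\hat J$ is bounded independently of $N$. Letting $N\to\infty$ and using the definition of $\chi$ or $\kappa$ proves the Claim.

\paragraph{Step 5: the multipliers.} By Step 1, there is a finite grid $\Gamma$ such that defect bounds of $\delta_0/2$ on $\Gamma$ imply bounds of $\delta_0$ everywhere. Every $H\in\mathcal H_T$ has $\tilde H(\star)\le(2m+3)\Lambda$. Put $K=2(2m+3)\Lambda/\delta_0$, and let $\mathcal L$ be the compact convex set of multipliers with $\lambda_0\ge0$ and total absolute value at most $K$.

Each single $H$ satisfies \eqref{eq:comp} for some $\lambda\in\mathcal L$. If its defects obey the bounds on $\Gamma$, take $\lambda=0$ and apply the Claim. Otherwise put weight $K$, with the appropriate sign, on a violated bound. The right side of \eqref{eq:comp} minus the left side is convex in $H$ and affine in $\lambda$. By the minimax theorem of \citet{Fan}, one $\lambda\in\mathcal L$ works for all $H$. \qed

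\end{document}
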